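\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\CC}{{\cal C}}
\newcommand{\loc}{{\rm loc}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Huge \bf Topological Rigidity}
\bigskip
\centerline{\Huge \bf of Strange Attractors}
\vspace{0.5in}

\centerline{\bf \large TABLE OF CONTENTS}
\bigskip

1 \ \ Statements of Results

2 \ \ Preliminaries

\medskip
\noindent PART I \ \ Tangencies and Rigidity
\medskip

3 \ \ Comparing Two Cantor Sets at a Tangency

4 \ \ Measure of Exceptional Parameters

\medskip
\noindent PART II \ \ H\'enon Attractors
\medskip

5 \ \ A Nonrecurrent Critical Point

6 \ \ Conjugacies between Attractors

\medskip
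\noindent APPENDIX
\medskip

A \ \ From Order to Linearity

\newpage

A uniformly hyperbolic attractor is flexible. A small perturbation changes its eigenvalues, Lyapunov exponents and dimension, and yet the perturbed map is topologically conjugate to the original one. The conjugacy is usually not differentiable, and it usually sends the SRB measure to a measure with no physical meaning.

The attractors of Benedicks and Carleson \cite{BC} and of Wang and Young \cite{WY} differ from these in that they contain folds. Wang and Young described their topological dynamics by a subshift, attached kneading sequences to a Cantor set of critical points, and raised the possibility of a kneading theory. The basic question for such a theory is how much of the map these data retain.

This paper shows that for almost every parameter they retain the smooth structure. A topological conjugacy between such attractors is smooth along the unstable manifold whose closure is the attractor. It preserves eigenvalues, and it carries the SRB measure to an SRB measure with the same exponents and dimension. The same mechanism operates for typical surface diffeomorphisms with a tangency, dissipative or not.

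The reason is as follows. At a fold, a Cantor set of unstable curves lies against a Cantor set of stable curves. Whether two given curves meet is a topological question, and its answer compares a number in one Cantor set with a number in the other. For typical maps, small pieces of the two sets occur in every relative position. Each set then serves as a ruler for the other.

\vskip .2in
\noindent {\large \bf Setting of this paper}
\bigskip

Part I concerns arbitrary smooth surface diffeomorphisms having a horseshoe whose stable and unstable laminations are tangent somewhere. Part II concerns strongly dissipative H\'enon maps with the parameters selected in \cite{WY}. The maps to which they are compared may come from any of the families treated in that paper.

\vskip .2in
\noindent {\large \bf Overview of Results}
\bigskip

\noindent {\bf Rigid horseshoes.} \ In a one-parameter family, outside a set of measure zero, every nonresonant horseshoe with an unfolding quadratic tangency is rigid: conjugacies to other hyperbolic models are smooth on it. Generic diffeomorphisms in Newhouse domains have such horseshoes.

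\bigskip
\noindent {\bf Tangencies inside strange attractors.} \ For every selected parameter, the H\'enon attractor contains a critical point whose orbit does not accumulate on the critical set. This point is a tangency of a horseshoe.

\bigskip
\noindent {\bf Rigid attractors.} \ For almost every selected parameter, the eigenvalues of the attractor and its SRB measure, with its exponents and dimension, are invariants of topological conjugacy within the class of \cite{WY}.

\bigskip
We mention the closest earlier work. Palis \cite{P} found that a tangency between invariant manifolds of saddles makes a ratio of logarithms of eigenvalues a topological invariant. De Melo \cite{dM} and Posthumus \cite{Po} showed that when this ratio is irrational, the conjugacy is severely constrained on those manifolds, and that in the homoclinic case both eigenvalues can be invariants. The last step in our Appendix is a version of their argument. For maps with infinitely many such invariants, see \cite{GST} and \cite{HMT}. These results come from exact tangencies between manifolds of periodic points, which a typical map does not have.

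Ures \cite{U} approximated H\'enon-like attractors by maps with exact tangencies. Boro\'nski and \v{S}timac \cite{BS} classified the H\'enon attractors of \cite{WY} up to topological conjugacy by their kneading sets. In rigidity theorems such as \cite{L} and \cite{CD}, equality of eigenvalues is a hypothesis, while here it is a conclusion. Relative positions of small pieces of two Cantor sets are the main tool of Moreira and Yoccoz \cite{MY}. The density argument in Section \ref{s4} resembles a lemma of Cassels \cite{Ca}, and the construction in Section \ref{s5} is in the spirit of Schmidt's game \cite{S}.

Our results have limits. We do not identify the exceptional parameters, and we do not prove that the conjugacy extends smoothly to a neighborhood of the whole attractor. Nor do we solve the main existence problem left by \cite{WY}, which is to do without strong dissipation.

Part I uses only standard hyperbolic theory. Part II also uses facts from \cite{WY}, all listed in Sect.~\ref{s2.3}. One elementary computation is postponed to the Appendix.

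\section{Statements of Results}

\subsection{Rigid horseshoes}

Let $f$ be a $C^2$ diffeomorphism of a surface onto its image. A {\bf horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set $\Lambda$. We write $X_\Lambda$ for the closure of $W^u(\Lambda)$ and assume that it is compact. A {\bf tangency of $\Lambda$} is a point at which $W^u(x)$ is tangent to $W^s(y)$ for some $x,y\in\Lambda$. These two points need not be periodic.

A {\bf hyperbolic model} of $\Lambda$ consists of a $C^2$ surface diffeomorphism $g$ and a continuous injection $h$, defined on $X_\Lambda$, such that $h\circ f=g\circ h$ and $h(\Lambda)$ is a hyperbolic set of $g$. The map $g$ need not be near $f$.

Each invariant manifold of a periodic saddle has a {\bf linearizing coordinate}. It is unique up to a scalar and is as smooth as the map.

\begin{definition}
$\Lambda$ is {\bf rigid} if for every hyperbolic model and every periodic $p\in\Lambda$, the restrictions of $h$ to $W^u(p)\cap\Lambda$ and to $W^s(p)\cap\Lambda$ are linear in the linearizing coordinates of $p$ and $h(p)$.
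\end{definition}

If $\Lambda$ is rigid, then $h$ preserves both eigenvalues of every periodic orbit in $\Lambda$. Moreover, $h|\Lambda$ is locally the restriction of a $C^1$ diffeomorphism. Indeed, in suitable $C^1$ coordinates $\Lambda$ is locally the product of two slices, which $C^1$ holonomies carry into the invariant manifolds of a periodic orbit.

We call $\Lambda$ {\bf nonresonant} if it contains periodic points $p$ and $q$, possibly equal, such that

\smallskip
(i) $W^u(p)\cap\Lambda$ meets both branches of $W^u(p)\setminus\{p\}$;

(ii) $\log|\mu_p|/\log|\lambda_q|$ is irrational.
\smallskip

\noindent Here $\mu_p$ is the unstable eigenvalue of $p$ and $\lambda_q$ is the stable eigenvalue of $q$. Condition (i) holds for all but finitely many periodic points, and it holds whenever $\mu_p<0$.

A set $E\subset\mathbb R$ is {\bf porous} if for each $t\in E$ there are $C>0$ and arbitrarily small $r$ for which $[t-Cr,t+Cr]\setminus E$ contains an interval of length $r$. A countable union of porous sets is {\bf $\sigma$-porous}. Such a set is meager, and it has measure zero by the Lebesgue density theorem.

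\begin{theorem}\label{t1} {\bf (Rigidity for typical parameters)} \
Let $\{f_t\}$ be a $C^3$ one-parameter family of surface diffeomorphisms. For all $t$ outside a $\sigma$-porous set the following holds. If a nonresonant horseshoe of $f_t$ has a quadratic tangency that unfolds with nonzero speed, then it is rigid.
\end{theorem}

\begin{coro}\label{c1} {\bf (Generic rigidity)} \
Let $M$ be a closed surface and $3\le r\le\infty$. For $f$ in a residual subset of ${\rm Diff}^r(M)$, every horseshoe with a quadratic tangency is rigid. The same holds among area-preserving diffeomorphisms.
\end{coro}

By Newhouse \cite{N}, there are nonempty open sets of diffeomorphisms all of which have such a horseshoe.

\subsection{H\'enon attractors}\label{s1.2}

By a {\bf WY map} we mean a map with selected parameters in any family satisfying the hypotheses of \cite[Sect.~1.1 or Theorem 8]{WY}. As in that paper, the width $\delta$ of the critical region is chosen small first, and then the dissipation parameter $b$. We impose finitely many further smallness conditions in the same order. The attracting set is denoted by $\Omega$ and its critical set by $\CC$.

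Consider the H\'enon family
$$
T_{a,b}(x,y)=(1-ax^2+y,\ bx)
$$
near $(a^*,0)$, where $a^*\in[1.5,2)$ and $x\mapsto 1-a^*x^2$ is a Misiurewicz map. For small $b\ne0$ the selected values of $a$ form a set $\Delta_b$ of positive measure. For $a\in\Delta_b$ there is a unique SRB measure $\nu$ \cite[Theorems 1 and 3, Corollary 3]{WY}.

The map $1-a^*x^2$ is transitive on a cycle of intervals containing $0$. Fix a periodic point with negative multiplier in the interior of this cycle; for $a^*$ near $2$, take the positive fixed point. Let $p$ be its continuation, and let $X\subset\Omega$ be the closure of the unstable manifold of the orbit of $p$. This is the {\bf H\'enon attractor}. It carries $\nu$.

\begin{theorem}\label{t2} {\bf (A nonrecurrent critical point)} \
For every $a\in\Delta_b$ there is a point $z\in\CC\cap X$ whose full orbit does not accumulate on $\CC$. It is a quadratic tangency of a horseshoe containing $p$, and this tangency unfolds with nonzero speed as $a$ varies.
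\end{theorem}

\begin{theorem}\label{t3} {\bf (Rigidity of H\'enon attractors)} \
For all $a\in\Delta_b$ outside a $\sigma$-porous set, $T=T_{a,b}$ has the following property. Let $\tilde T$ be any WY map, and let $h:X\to\tilde\Omega$ be a continuous injection with $h\circ T=\tilde T\circ h$. Then:
\begin{itemize}
\item[(1)] $h$ maps $W^u(p)$ onto $W^u(h(p))$ and is linear in linearizing coordinates. In particular it is $C^3$ there, and analytic if $\tilde T$ is analytic.
\item[(2)] On every horseshoe containing $p$, $h$ is locally the restriction of a $C^1$ diffeomorphism. It preserves both eigenvalues of every saddle homoclinically related to $p$.
\item[(3)] $h_*\nu$ is an SRB measure of $\tilde T$. It has the same Lyapunov exponents and Hausdorff dimension as $\nu$.
\end{itemize}
\end{theorem}

\section{Preliminaries}

\subsection{Hyperbolic sets}

We use three standard facts.

\medskip
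\noindent {\bf (H1)} \ The local stable and unstable laminations of a horseshoe of a $C^2$ surface diffeomorphism extend to $C^1$ foliations. Hence holonomies between transversals are $C^1$, with nonzero derivatives that depend continuously on the leaf and on the transversals \cite[Appendix 1]{PT}, \cite{PR}.

\medskip
\noindent {\bf (H2)} \ In a $C^3$ family, the local invariant manifolds of the continuation of $x\in\Lambda$ are $C^1$ in the parameter. Their velocities depend continuously on $x$.

\medskip
\noindent {\bf (H3)} \ An infinite, totally disconnected, chain transitive hyperbolic set is contained in a horseshoe \cite{A}. One approximates its subshift by a transitive subshift of finite type and uses shadowing.

\medskip
Let $(g,h)$ be a hyperbolic model of $\Lambda$. Local invariant manifolds are characterized by closeness of orbits, so $h$ preserves the local product structure. Thus $h(\Lambda)$ is a horseshoe, and $h$ maps each $W^u(x)$, $x\in\Lambda$, homeomorphically onto $W^u(hx)$. We take the local manifolds of $f$ small enough that $h$ maps them into local manifolds of $g$.

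\subsection{Small copies of a slice}\label{s2.2}

Let $p\in\Lambda$ be periodic, let $\varphi:\mathbb R\to W^u(p)$ be a linearizing parametrization, and put $A=\varphi^{-1}(\Lambda)$. An {\bf anchor} for $p$ is a point $y\in\Lambda$ together with an integer $n\ge0$ such that $f^ny\in W^s_\loc(p)$. For small $v\in A$ let
$$
y(v)=f^{-n}\big(W^s_\loc(\varphi(v))\cap W^u_\loc(f^ny)\big)\ \in\ \Lambda\cap W^u_\loc(y).
$$
Thus $y(0)=y$. We write $\ell(\cdot,\cdot)$ for signed length along a local leaf.

\begin{lemma}\label{l2.1}
We have $\ell(y,y(v))=c\,v\,(1+o(1))$ as $v\to0$, uniformly over all anchors. The number $c$ depends on the anchor, and $|c|\cdot\|Df^n|E^u_y\|$ is bounded above and away from zero.
\end{lemma}

\noindent {\bf Proof:} \ For $n=0$ this is (H1). The distortion of $f^{-n}$ on an unstable segment of length $O(|v|)$ is $1+O(|v|)$, uniformly in $n$. \hfill$\square$

\medskip
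Using $f^{-1}$ and a periodic point $q$, we obtain in the same way a set $B\subset\mathbb R$ representing $W^s(q)\cap\Lambda$, anchors $x$, and points $x(w)\in W^s_\loc(x)$ for small $w\in B$.

In a hyperbolic model, $h$ induces maps $\alpha:A\to\mathbb R$ and $\beta:B\to\mathbb R$ in linearizing coordinates. It sends anchors to anchors, and
\begin{equation}\label{e1}
h(y(v))=(hy)(\alpha(v)),\qquad h(x(w))=(hx)(\beta(w)).
\end{equation}

\subsection{Facts about WY maps}\label{s2.3}

This subsection is needed only in Part II. The numbers in brackets refer to the 1999 version of \cite{WY}. The letter $K$ denotes constants independent of $b$, and we write $b$ for $|b|$ in estimates. The trapping strip is $R_0$. We have $R_k=T^kR_0$ and $\Omega=\bigcap R_k$. A {\bf $C^2(b)$-curve} has slope and curvature at most $Kb$.

\medskip
\noindent {\bf (F1) Contracted directions} [Sects.~2.1, 2.2, 2.6]. \ Suppose $\|DT^i(z)\|\ge K^{-i}$ for all $i>0$. Then the most contracted direction $e_n$ of $DT^n$ is defined, with derivative at most $K$, on the $K^{-n}$-neighborhood of $z$. It satisfies $\|DT^ie_n\|\le(Kb)^i$ for $i\le n$. At $z$ the $e_n$ converge, with $|e_n-e_\infty|\le(Kb)^n$.

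Through $z$ passes a stable curve, of length at least $K^{-1}$ or reaching $\partial R_0$, whose points have the same properties. In the critical region, the $x$-derivative of the slope of $e_n$ has absolute value at least $K^{-1}$. Integral curves there are therefore shaped like parabolas.

\medskip
\noindent {\bf (F2) Critical regions} [Theorem 1, Sect.~5.3]. \ We have $\CC=\bigcap_k\CC^{(k)}$, where $\CC^{(0)}$ is the part of $R_0$ within horizontal distance $\delta$ of the one-dimensional critical points. A component $Q^{(k)}$ of $\CC^{(k)}$ is bounded by two vertical segments and two $C^2(b)$-arcs of $\partial R_k$. These arcs have length about $\min(2\delta,\rho^k)$ and are $O(b^{k/2})$ apart, where $\rho<1$ is independent of $b$. Each component of $Q^{(k-1)}\cap R_k$ stretches across $Q^{(k-1)}$ and contains exactly one $Q^{(k)}$.

Each of the two arcs is tangent to $e_\infty$ at a point within $O(b^{k/4})$ of its midpoint, and $\CC$ is the accumulation set of these points. At these points and on $\CC$, $\|DT^n\|\ge K^{-1}e^{cn}$ with $c>0$.

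For $z\in\CC^{(0)}\setminus\CC$, let $d_\CC(z)$ be the horizontal distance from $z$ to the midpoint of the smallest $Q^{(k)}$ containing it. On $\CC$ set $d_\CC=0$, and outside $\CC^{(0)}$ set $d_\CC=\delta$.

\medskip
\noindent {\bf (F3) Hyperbolicity and coding} [Theorems 2(1) and 6]. \ A compact invariant subset of $\Omega\setminus\CC$ is hyperbolic. A compact subset of $\Omega$ that misses the orbit of $\CC$ is totally disconnected, because the symbolic coding is one-to-one over it.

\medskip
\noindent {\bf (F4) Unstable curves} [Claim 7.2, Lemma 2.8, Corollaries 4.2 and 4.3, Sects.~5.1 and 6.1, Lemma 8.2]. \ Let $\gamma$ be a segment of the unstable manifold of an orbit that avoids $\CC^{(0)}$. The orbit of $\xi\in\gamma$ alternates between free stretches and bound periods, during which it follows a critical orbit. A bound period starts at each {\bf free return} to $\CC^{(0)}$. Put $d_n=d_\CC(T^n\xi)$, and let $D_n$ be the expansion of $T^n$ along $\gamma$ at $\xi$.
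\begin{itemize}
\item[(a)] After a free return $i$, we have $d_j\ge d_i/2$ until the next free return $n$. At that return, $D_n\ge d_i^{-1/2}D_i$.
\item[(b)] There is a constant $C_0$ with the following property. Suppose $n$ is a free return, $C_0rD_n\le1$, and $C_0rD_i\le d_i^{5/4}$ at all earlier free returns $i$. Then the points of $\gamma$ within $r$ of $\xi$ may be given the same bound periods up to time $n$. On this segment $D_n$ varies by a factor at most $C_0$, and its $n$th image is a free $C^2(b)$-curve.
\item[(c)] For a free segment in $\CC^{(0)}$ there is a number $x_*$ such that $0.9|x-x_*|\le d_\CC\le1.1|x-x_*|$ along the segment.
\end{itemize}
Statement (b) is Lemma 8.2 applied at successive returns. That lemma allows images of length comparable to $d_i/\log^2d_i$.

\medskip
\noindent {\bf (F5) Growth} [Sublemma 9.1 and the proof of Lemma 10.3]. \ Let $\sigma$ be a free segment of length $l<\delta$, in an unstable manifold as in (F4) or in some $\partial R_k$. For some $n\le K\log(1/l)$, $T^n\sigma$ contains a $C^2(b)$-curve crossing a component of $\CC^{(0)}$. The horizontal sides of the $Q^{(k)}$ are free.

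\medskip
\noindent {\bf (F6) SRB measures} [Sects.~8.1--8.3]. \ Inside each component of $\CC^{(0)}$ there is a family of stable curves as in (F1) that join the top of $R_0$ to the bottom. They meet $\partial R_0$ in a set of positive length, and their points are generic for ergodic SRB measures. Each such measure gives positive mass to points on these curves whose local unstable manifolds are $C^1$ limits of free segments of a fixed length. On an unstable manifold as in (F4), almost every point is generic for an SRB measure. This is the density argument in the proof of Proposition 8.2.

\medskip
\noindent {\bf (F7) Parameter derivatives} [Proposition 6.1]. \ Let $z\in\CC$, and let $z(a)$ be a curve through $z$ with velocity at most $Kb$. Then $\|\frac{d}{da}T_a^n(z(a))\|\to\infty$. Proposition 6.1 is stated for continuations of the points in (F2). Its proof uses only bounds on the initial velocity, and its estimate passes to $\CC$ by continuity.

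\medskip
We record one consequence of (F1).

\begin{lemma}\label{l2.2}
The tangent field of a family of stable curves as in (F1) is Lipschitz. Its holonomies between transversals are therefore bi-Lipschitz.
\end{lemma}

\noindent {\bf Proof:} \ Take two points on these curves at a small distance $d$, and let $n$ be the largest integer with $d\le K^{-n}$. The field $e_n$ is defined on the segment joining them. So the two values of $e_\infty$ differ by at most $Kd+2(Kb)^n=O(d)$. Now apply Gronwall's inequality. \hfill$\square$

\vskip .3in
\centerline{\large\bf PART I \ \ Tangencies and Rigidity}

\section{Comparing Two Cantor Sets at a Tangency}\label{s3}

\subsection{The splitting function}

Let $z$ be a tangency of $\Lambda$. Choose $N$ large and $x_*,y_*\in\Lambda$ with
$$
z\in f^NW^u_\loc(x_*)\cap f^{-N}W^s_\loc(y_*).
$$
Let $x$ and $y$ range over small open and closed neighborhoods of $x_*$ and $y_*$ in $\Lambda$. In smooth coordinates near $z$, the curves $f^NW^u_\loc(x)$ and $f^{-N}W^s_\loc(y)$ are graphs of functions $u_x$ and $s_y$ over a fixed compact interval $I$.

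We say $(x_*,y_*)$ is a {\bf contact} if $u_{x_*}-s_{y_*}$ vanishes at one interior point of $I$ and, after a choice of orientation, is negative elsewhere. We then shrink the neighborhoods so that $u_x<s_y$ on $\partial I$, and call this arrangement a {\bf box}. Put
$$
\Theta(x,y)=\max_I\,(u_x-s_y).
$$
The two graphs meet if and only if $\Theta(x,y)\ge0$. The box is {\bf quadratic} if $(u_x-s_y)''<0$ throughout. Every quadratic tangency lies in a quadratic box, and in such a box every zero of $\Theta$ is a contact.

\begin{lemma}\label{l3.1}
At a contact $(x_*,y_*)$ there are $\kappa_1,\kappa_2\ne0$ such that
$$
\Theta(x',y')-\Theta(x,y)=\kappa_1\ell(y,y')+\kappa_2\ell(x,x')+o\big(|\ell(y,y')|+|\ell(x,x')|\big)
$$
as $x,x'\to x_*$ and $y,y'\to y_*$ with $x'\in W^s_\loc(x)$ and $y'\in W^u_\loc(y)$.
\end{lemma}

\noindent {\bf Proof:} \ Let the two maxima be attained at $\xi$ and $\xi'$. Their difference lies between the values of $(u_{x'}-u_x)-(s_{y'}-s_y)$ at $\xi$ and at $\xi'$. Both points tend to the point of contact. Apply (H1) to the holonomies onto the vertical lines through $\xi$ and $\xi'$. \hfill$\square$

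\medskip
The lemma makes no assumption on the order of contact. This matters because the corresponding contact of $g$ could be flat.

\begin{lemma}\label{l3.2}
Let $(g,h)$ be a hyperbolic model. Let $(x_*,y_*)$ be a contact at $z$ that is a limit of pairs with $\Theta<0$. Then $(hx_*,hy_*)$ is a contact of $g$ at $hz$. If $\tilde\Theta$ is its splitting function, then for $(x,y)$ near $(x_*,y_*)$,
$$
\Theta(x,y)\ge0\iff\tilde\Theta(hx,hy)\ge0 .
$$
\end{lemma}

\noindent {\bf Proof:} \ The map $h$ sends unstable leaves homeomorphically to unstable leaves. Whether a point near $z$ lies on $s_y$ is decided by the closeness of two forward orbits. So $h$ matches the intersections of $u_x$ and $s_y$ near $z$ with those of the corresponding curves of $g$ near $hz$.

In particular, $hz$ is an isolated intersection of the curves corresponding to $x_*$ and $y_*$. It is not a topological crossing, since some nearby pairs are disjoint. Hence it is a contact. As $(x,y)\to(x_*,y_*)$, all intersections in the two boxes tend to $z$ and $hz$ respectively, and the equivalence follows. \hfill$\square$

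\subsection{Configurations}

Fix $p$ and $q$ as in the definition of nonresonance. Let $k$ be twice a common multiple of their periods. Let $\mu>1$ be the unstable eigenvalue of $f^k$ at $p$, and let $\lambda\in(0,1)$ be its stable eigenvalue at $q$. We scale the linearizing coordinates so that $1\in A$ and $1\in B$, and in a model so that $\alpha(1)=\beta(1)=1$.

A {\bf configuration} in a box consists of an anchor $y$ for $p$ and an anchor $x$ for $q$, both in the box, together with integers $i$ and $j$. Its {\bf depth} is $\min(i,j)$. It determines the function
$$
F(v,w)=\Theta\big(x(\lambda^jw),\,y(\mu^{-i}v)\big),
$$
which is defined on any given bounded part of $A\times B$ once the depth is large. The {\bf position} of the configuration is the vector
$$
\pi=(\pi_0,\pi_1,\pi_2)=\big(F(0,0),\ F(1,0)-F(0,0),\ F(0,1)-F(0,0)\big).
$$
Suppose the depth tends to infinity while $(x,y)$ tends to a contact. Lemmas \ref{l2.1} and \ref{l3.1} then give
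\begin{equation}\label{e2}
\pi_1=\kappa_1c\,\mu^{-i}(1+o(1)),\qquad \pi_2=\kappa_2c'\lambda^j(1+o(1)),
\end{equation}
where $c$ and $c'$ are the constants of the two anchors. For fixed $(v,w)$ they also give
\begin{equation}\label{e3}
F(v,w)=\pi_0+\pi_1v+\pi_2w+o(|\pi_1|+|\pi_2|).
\end{equation}

By a {\bf quadrant} we mean one of the four sets $\{\pm\pi_1>0,\ \pm\pi_2>0\}$ in $\mathbb R^3$.

\begin{definition}
A quadratic box is {\bf rich} if, for some quadrant, every vector in it is a limit of positive multiples of positions of configurations whose depths tend to infinity.
\end{definition}

\begin{proposition}\label{p3.1}
A nonresonant horseshoe with a rich box is rigid.
\end{proposition}

\noindent {\bf Proof:} \ Let $(g,h)$ be a hyperbolic model. Take a vector $P$ in the given quadrant, and configurations whose rescaled positions tend to $P$. Since $\pi_1\to0$, also $\pi_0\to0$. Along a subsequence, therefore, $(x,y)$ tends to a contact. The set $A$ is unbounded in both directions, so by (\ref{e3}) this contact is a limit of pairs with $\Theta<0$. Thus Lemma \ref{l3.2} applies.

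The images of our configurations are configurations for $g$, with positions $\tilde\pi\neq0$. Pass to a subsequence along which $\tilde\pi/|\tilde\pi|$ tends to a unit vector $\tilde P$. Using (\ref{e1}), Lemma \ref{l3.2}, and (\ref{e3}) for both maps, we obtain
\begin{equation}\label{e4}
\big(P_0+P_1v+P_2w\big)\,\big(\tilde P_0+\tilde P_1\alpha(v)+\tilde P_2\beta(w)\big)\ \ge\ 0
\qquad\text{on } A\times B .
\end{equation}
We may replace $(P,\tilde P)$ by $(-P,-\tilde P)$. We may also reverse the orientations of $W^u(p)$ and $W^u(hp)$. So we may assume that the quadrant is $\{P_1<0<P_2\}$. Lemma \ref{lA} now shows that $\alpha$ and $\beta$ are linear.

Let $p'\in\Lambda$ be any other periodic point, with induced map $\alpha'$. Choose an anchor for $p'$ on $W^u(p)$. By (\ref{e1}), Lemma \ref{l2.1} for both maps, and the linearity of $\alpha$, the map $\alpha'$ has a nonzero derivative at $0$. It also conjugates two linear expansions. These expansions are therefore equal, and $\alpha'$ is linear. Stable manifolds are treated in the same way. \hfill$\square$

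\section{Measure of Exceptional Parameters}\label{s4}

\noindent {\bf Proof of Theorem \ref{t1}:} \ Every horseshoe is the maximal invariant set in a finite union of sets from a countable base. The conditions that a box be quadratic and that its tangencies unfold are open. By second countability, it suffices to treat one continued horseshoe, one pair $p,q$ and one quadratic box, over an interval $J$ on which $\partial_t(u_x-s_y)$ never vanishes in the box.

Configurations are continued along with $\Lambda$, as are the points chosen to have coordinate $1$. Each position $\pi(t)$ is then continuous in $t$. Let $E\subset J$ be the set of parameters at which the box contains a tangency and $\log\mu/\log\lambda$ is irrational.

Choose an integer $m$ and four open cones, one in each quadrant. Let $G\subset J$ be the open set of parameters at which some configuration of depth at least $m$ has its position in one of these cones.

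\medskip
\noindent {\bf Claim.} \ {\it $E\setminus G$ is porous.}

\medskip
\noindent {\it Proof of Claim:} \ Fix $t\in E$ and a contact $(x_*,y_*)$. Let $r>0$ be small, and choose $n$ so that $\|Df^n|E^u_{y_*}\|$ is comparable to $1/r$. By transitivity, $W^u_\loc(f^ny_*)\cap\Lambda$ contains a point that enters $W^s_\loc(p)$ after a bounded number of iterates. Its $f^{-n}$-image is an anchor $y\in W^u_\loc(y_*)$ with $\ell(y_*,y)=O(r)$ and $|c|$ comparable to $r$. In the same way we find an anchor $x\in W^s_\loc(x_*)$ with $\ell(x_*,x)=O(r)$ and $|c'|$ comparable to $r$. By Lemma \ref{l3.1}, $\Theta(x,y)=O(r)$.

The signs of $\kappa_1c$ and $\kappa_2c'$ select a quadrant. Fix a vector $P$ in its cone. The ratio $|c'/c|$ stays in a compact subset of $(0,\infty)$. For every $m'$, the numbers $\mu^i\lambda^j$ with $i,j\ge m'$ are dense in $(0,\infty)$. By (\ref{e2}) we can therefore make $\pi_2/\pi_1$ as close as we wish to $P_2/P_1$ with a pair $i,j\ge m$ taken from a {\it finite set independent of $r$}. For this configuration $|\pi_1|$ and $|\pi_2|$ are comparable to $r$.

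Now vary the parameter. Let $\omega\ne0$ be the value of $\partial_t(u_{x_*}-s_{y_*})$ at the point of contact. By (H2) and the comparison of maxima used in Lemma \ref{l3.1}, for each fixed $C$ we have
$$
\pi(t')=\pi(t)+\big(\omega(t'-t),\,0,\,0\big)+o(r)\qquad\text{for } |t'-t|\le Cr .
$$
If $C$ is large, then $\pi_0/\pi_1$ passes through the value $P_0/P_1$. Hence $\pi(t')$ lies in the cone for all $t'$ in an interval of length comparable to $r$. This interval is contained in $G$. \hfill$\diamondsuit$

\medskip
Let $m$ vary, and let the cones range over a countable base. The union of the sets $E\setminus G$ is $\sigma$-porous. Suppose the box is not rich at some $t\in E$. Then each quadrant contains a basic cone that is missed by all sufficiently deep configurations, so $t$ belongs to this union. At all other $t\in E$, Proposition \ref{p3.1} applies. \hfill$\square$

\bigskip
\noindent {\bf Proof of Corollary \ref{c1}:} \ Generically, $\log|\mu_p|/\log|\lambda_q|$ is irrational for all saddles $p,q$ on distinct orbits. Every horseshoe is then nonresonant.

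The orbit of a tangency $z$ accumulates only on $\Lambda$, and $z\notin\Lambda$. So there is a flow $\psi^t$, supported near $z$, for which $\psi^t\circ f$ unfolds the tangency with nonzero speed. It can be chosen area-preserving. As above, it suffices to treat one open set $\cal V$ of maps, with one box and one such flow.

Define $G\subset\cal V$ as before, and let $E_0\subset\cal V$ be the set of maps with a tangency in the box. Then $E_0\setminus G$ is closed in $\cal V$. If it had interior, the interior would contain a nonresonant map $f$, and the Claim would fail for the family $\psi^t\circ f$. So $E_0\setminus G$ is nowhere dense. Outside countably many such sets, every box with a tangency is rich. \hfill$\square$

\vskip .3in
\centerline{\large\bf PART II \ \ H\'enon Attractors}

\section{A Nonrecurrent Critical Point}\label{s5}

In this section $T=T_{a,b}$ with $a\in\Delta_b$, and we prove Theorem \ref{t2}. The parameter is fixed. We keep a critical orbit away from $\CC$ by changing, more and more slightly, the unstable leaf on which it starts.

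\subsection{A Cantor set of critical futures}\label{s5.1}

We begin with three objects for the map $1-a^*x^2$. They exist because its return map to an interval of the transitive cycle is locally eventually onto. The first is a transitive expanding Cantor set of finite type that contains the periodic point of Sect.~\ref{s1.2}. The second is a backward orbit of $0$ that converges to this periodic orbit. Choose $\delta$ so small that both stay outside $[-2\delta,2\delta]$, apart from the point $0$ itself. The third is a preimage of the periodic point in $(\delta/4,\delta/2)$ whose orbit does not contain $0$.

For $(a,b)$ near $(a^*,0)$, these objects give the following.
\begin{itemize}
\item[(i)] There is a horseshoe $\Lambda_0\ni p$ disjoint from $\CC^{(0)}$.
\item[(ii)] There is a Cantor family of leaves of $W^u(\Lambda_0)$, indexed by a stable slice of $\Lambda_0$, whose pasts avoid $\CC^{(0)}$. They are $C^2(b)$-graphs $u$ over $[-\delta,\delta]$, with $|\partial_au|\le Kb$.
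\item[(iii)] There is an arc of the stable manifold of the orbit of $p$ that joins the top of $\CC^{(0)}$ to the bottom and is transverse to all $C^2(b)$-curves.
\end{itemize}

Each leaf $u$ in (ii) lies in $\Omega$ and crosses $\CC^{(0)}$. By (F2) it crosses a nested sequence of regions $Q^{(k)}$, so it contains a point $z_u\in\CC$. These regions are so thin that $u$ is tangent to $e_\infty$ at $z_u$. Let $s_u$ be the stable curve through $z_u$. It is a parabola opening upward, and it touches $u$ quadratically.

Fix one leaf $\gamma$ of the family, other than the lowest. Restrict $u$ to a small open and closed subfamily lying below $\gamma$. The right arm of each $s_u$ crosses $\gamma$ transversally at a point $\xi_u$. Let $Z\subset\gamma$ be the compact set of these points.

\begin{lemma}\label{l5.1}
There are constants $C_1$ and $r_0$, depending on $T$, with the following property. For every $\xi\in Z$ and $r<r_0$, some point of $Z$ lies at a distance between $r$ and $C_1r$ from $\xi$.
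\end{lemma}

\noindent {\bf Proof:} \ Slices of a horseshoe have this property by bounded distortion. It is therefore enough to show that $u\mapsto\xi_u$ is bi-Lipschitz.

Let $u'>u$. We have $\max(u-s_u)=\max(u'-s_{u'})=0$. Hence $s_{u'}-s_u\ge u'-u$ above $z_u$, and $s_{u'}-s_u\le u'-u$ above $z_{u'}$. By (H1) and Lemma \ref{l2.2}, each of these two differences varies by a bounded factor along the curves. So they are comparable everywhere. Since the crossings with $\gamma$ are uniformly transverse, they are also comparable to $|\xi_{u'}-\xi_u|$. \hfill$\square$

\subsection{Avoiding the critical set}

\begin{lemma}\label{l5.2}
There is $\xi\in Z$ with $\inf_{n\ge0}d_\CC(T^n\xi)>0$.
\end{lemma}

\noindent {\bf Proof:} \ Below, $C$ denotes constants that depend on $C_0$ and $C_1$, and $\varepsilon>0$ is small compared with all of them. In particular $d_0>\varepsilon$ on $Z$.

Start with any $\xi^1\in Z$ and put $n_0=0$. Given $\xi^k$, let $n_k$ be its first free return after $n_{k-1}$ with $d_{n_k}<\varepsilon$, and put
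$$
r_k=\varepsilon/D_{n_k}(\xi^k).
$$
We maintain the hypothesis that $d_i(\xi^k)\ge\varepsilon/2$ at all free returns $i<n_k$. If $n_k$ does not exist, we stop and take $\xi=\xi^k$.

At a free return $i<n_k$, (F4)(a) and the hypothesis give
\begin{equation}\label{e5}
r_kD_i\ \le\ \varepsilon\,d_i^{1/2}\ \le\ 2\varepsilon^{1/4}d_i^{5/4}.
\end{equation}
So (F4)(b) applies up to time $n_k$ to the segment of radius $Cr_k$ about $\xi^k$. By Lemma \ref{l5.1}, this segment contains a point $\xi^{k+1}\in Z$ whose image at time $n_k$ is at a horizontal distance between $4\varepsilon$ and $C\varepsilon$ from that of $\xi^k$. By (F4)(c),
$$
2\varepsilon\le d_{n_k}(\xi^{k+1})\le C\varepsilon .
$$
Using (F4)(a) again, we get $r_{k+1}\le C\varepsilon^{1/2}r_k\le r_k/2$.

It follows that all later points lie within $Cr_k$ of $\xi^k$. By (\ref{e5}), their images at a free return $i<n_k$ lie within $C\varepsilon^{1/4}d_i$ of the image of $\xi^k$. For the first $k$ with $i<n_k$ we have $d_i(\xi^k)\ge\varepsilon$. By (F4)(c), $d_i\ge\varepsilon/2$ for all later points. This maintains the hypothesis.

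The limit $\xi=\lim\xi^k\in Z$ has $d_i\ge\varepsilon/2$ at every free return. By (F4)(a) it has $d_n\ge\varepsilon/4$ for all $n\ge0$. \hfill$\square$

\subsection{Proof of Theorem \ref{t2}}

Let $\xi=\xi_u$ be given by Lemma \ref{l5.2}, and put $z=z_u$. The backward orbit of $z$ tends to $\Lambda_0$. Its forward orbit has the same limit set $L$ as that of $\xi$. The set $L$ is disjoint from $\CC$, because $d_\CC\le\rho^k$ on $\CC^{(k)}$. By (F3), $L$ is hyperbolic and totally disconnected. Being an $\omega$-limit set, it is chain transitive.

\medskip
\noindent {\it The horseshoe.} \ The orbit of $\xi$ is a transverse connection from $\Lambda_0$ to $L$. We need a connection in the other direction.

For infinitely many $n$, $T^n\gamma$ contains a free segment of a fixed small length centered at $T^n\xi$. At free returns this follows from (F4)(a) and (b). If there are only finitely many free returns, it follows from the uniform expansion outside $\CC^{(0)}$. By the inclination lemma, a subsequence of these segments converges in $C^1$ to an unstable segment through a point of $L$. By (F5), each segment has an iterate of bounded order that contains a $C^2(b)$-curve crossing $\CC^{(0)}$. The limit segment therefore has an iterate meeting the arc in (iii) transversally, at a point $\zeta$.

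The union of $\Lambda_0$, $L$ and the orbits of $\xi$ and $\zeta$ is compact, hyperbolic, totally disconnected and chain transitive. By (H3) it lies in a horseshoe $\Lambda$. The curves $u$ and $s_u$ lie in $W^u(\Lambda)$ and $W^s(\Lambda)$ respectively, so $z$ is a quadratic tangency of $\Lambda$.

\medskip
\noindent {\it The speed.} \ Continue $\Lambda$ and the two leaves as $a$ varies. Let $z(a)$ and $z'(a)$ be the points of the unstable and the stable leaf on the vertical line through $z$. By (ii) and (F7), $\frac d{da}T_a^n(z(a))$ is unbounded in $n$. On the other hand, $\frac d{da}T_a^n(z'(a))$ is bounded, by (H2) and the contraction along stable leaves. So $z(a)$ and $z'(a)$ have different velocities. \hfill$\square$

\section{Conjugacies between Attractors}\label{s6}

\subsection{Horseshoes are mapped to horseshoes}

In this subsection the notation of Sect.~\ref{s2.3} refers to $\tilde T$.

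\begin{lemma}\label{l6.1}
Let $k$ be large, and let $J\subset Q^{(k)}$ be an arc of horizontal extent at least $\rho^k/K$. For some $n\le Kk$, the $n$th image of a subarc of $J$ is within Hausdorff distance $b^{k/4}$ of a $C^2(b)$-curve crossing a component of $\CC^{(0)}$.
\end{lemma}

\noindent {\bf Proof:} \ Project $J$ vertically to a horizontal side of $Q^{(k)}$, and apply (F5) to the projection. Take a subarc of $J$ that projects onto the piece which becomes the crossing curve. After $n\le Kk$ iterates the error is at most $K^nb^{k/2}$, which is less than $b^{k/4}$ for small $b$. \hfill$\square$

\begin{proposition}\label{p6.1}
Let $h:X\to\tilde\Omega$ be a continuous injection with $h\circ T=\tilde T\circ h$, and let $\Lambda\ni p$ be a horseshoe of $T$. Then $h(\Lambda)$ is hyperbolic.
\end{proposition}

\noindent {\bf Proof:} \ By (F3) it suffices to show that $h(\Lambda)$ misses the critical set. Suppose that $z=h(x)$ is critical, with $x\in\Lambda$. Let $Q=Q^{(k)}$ contain $z$, with $k$ large.

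For $m=[k/K]$, the field $e_m$ is defined on the $\rho^k$-neighborhood of $z$. Let $\Pi$ be its integral curve through a point of $Q$ at horizontal distance $\rho^k/K$ from $z$. The height of $Q$ is much smaller than $\rho^{2k}$. So by (F1) and (F2), the parabola $\Pi$ cuts across $Q$ on both sides of $z$, at distances comparable to $\rho^k$.

Both halves of the arc $h(W^u_\loc(x))$ leave $Q$. They lie in $\tilde\Omega$, so they leave through vertical sides, and hence they meet $\Pi$. Let $J_k\ni z$ be the subarc between the first meeting points on the two halves. By Lemma \ref{l6.1} there is a time $n_k\le Kk$ at which the image of $J_k$ has diameter at least $\delta$. But the endpoints of $J_k$ lie on $\Pi$. For $n\le n_k$ and small $b$, the distance between their $n$th images is therefore at most
$$
K\rho^k\max\{1,\ (Kb)^mK^{n}\}\ \le\ K\rho^k .
$$

Now apply $h^{-1}$, which is uniformly continuous. We obtain unstable segments through $x$ that shrink to $x$ as $k\to\infty$. Their images reach a fixed diameter, while up to that time the images of their endpoints stay arbitrarily close. This is impossible. When the image of such a segment first exceeds a small fixed length, it lies in a local unstable manifold of a point of $\Lambda$, so its endpoints are a definite distance apart. \hfill$\square$

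\subsection{Proof of Theorem \ref{t3}}

The unstable eigenvalue $\mu_p$ is negative, and $|\mu_p\lambda_p|$ is a fixed power of $|b|$. For $b=0$, $\mu_p$ is a nonconstant algebraic function of $a$, since all multipliers tend to infinity with $a$. For small $b$ it is therefore analytic and nonconstant. So except for countably many $a$, every horseshoe containing $p$ is nonresonant, with $q=p$.

We discard these parameters and the $\sigma$-porous set given by Theorem \ref{t1}. Let $a\in\Delta_b$ be any remaining parameter.

\medskip
\noindent {\it Proof of (2).} \ By (H3), any horseshoe containing $p$ lies in a larger horseshoe $\Lambda$ that also contains the one in Theorem \ref{t2}. The same is true of any saddle homoclinically related to $p$. We have $X_\Lambda=X$. By Theorem \ref{t1}, $\Lambda$ is rigid. By Proposition \ref{p6.1}, $(\tilde T,h)$ is a hyperbolic model of $\Lambda$. This proves (2).

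\medskip
\noindent {\it Proof of (1).} \ By (F5) and (iii) of Sect.~\ref{s5.1}, transverse homoclinic points of the orbit of $p$ are dense in $W^u(p)$. Any two of them lie in a horseshoe $\Lambda$ as above, and $h$ is linear on $W^u(p)\cap\Lambda$. So $h$ agrees with a single linear map on a dense subset of $W^u(p)$, and hence on all of it.

\medskip
\noindent {\it Proof of (3).} \ By (F6), almost every point on the unstable manifold of the orbit of $p$ is generic for $\nu$. By (1), almost every point of its image $W$ under $h$ is generic for $h_*\nu$.

The invariant set $W$ contains arcs, so by (F3) it contains a critical point of $\tilde T$. An arc of $W$ through this point leaves all sufficiently small regions $Q^{(k)}$ around it. By Lemma \ref{l6.1}, a compact arc of $W$ meets a subfamily of positive measure of the stable curves in (F6). By Lemma \ref{l2.2}, projection along these curves to $\partial R_0$ is Lipschitz, so the intersection has positive length in $W$. Some point of $W$ is therefore generic both for $h_*\nu$ and for an SRB measure of $\tilde T$. These two measures coincide.

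The positive exponents of $\nu$ and $h_*\nu$ are equal, because by the entropy formula each equals the common entropy. For the negative exponents, note that the stable curves in (F6) cross the leaves in (ii) of Sect.~\ref{s5.1} transversally. By (F5), the unstable manifolds in (F6) have iterates that cross the arc in (iii) transversally. Katok's closing lemma \cite{K} then shows that $\nu$ is a limit of periodic measures homoclinically related to $p$. By (2), the continuous function $\log|\det D\tilde T|\circ h$ has integral $\log|b|$ for each of these measures, and hence for $\nu$. So the sums of the two exponents agree.

Finally, Young's formula \cite{Y} expresses the dimension of each measure in terms of its entropy and exponents. \hfill$\square$

\appendix
\section{From Order to Linearity}

\begin{lemma}\label{lA}
Let $\mu,\tilde\mu>1$ and $0<\lambda,\tilde\lambda<1$, with $\log\mu/\log\lambda$ irrational. Let $A=\mu A\subset\mathbb R$ contain $0$ and points of both signs, and let $B=\lambda B\subset\mathbb R$ contain $0$ and $1$. Let $\alpha:A\to\mathbb R$ be strictly increasing and $\beta:B\to\mathbb R$ injective, with
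$$
\alpha(\mu v)=\tilde\mu\,\alpha(v),\qquad\beta(\lambda w)=\tilde\lambda\,\beta(w),\qquad\beta(1)=1 .
$$
Suppose that for every $P$ with $P_1<0<P_2$ there is $\tilde P\ne0$ satisfying (\ref{e4}). Then $\alpha$ and $\beta$ are linear.
\end{lemma}

\noindent {\bf Proof:} \ {\it Step 1. A reformulation.} \ Fix $w$. The second factor in (\ref{e4}) is $\ge0$ for very negative $v$ and $\le0$ for very positive $v$. So $\tilde P_1\le0$. If $\tilde P_1=0$, then $\tilde P_0+\tilde P_2\beta(w)=0$ for every $w$, which forces $\tilde P=0$. Hence $\tilde P_1<0$.

The hypothesis now says that for every increasing affine map $L$ there is an affine map $\tilde L$ such that
\begin{equation}\label{e6}
v<L(w)\ \Rightarrow\ \alpha(v)\le\tilde L(\beta(w)),\qquad
v>L(w)\ \Rightarrow\ \alpha(v)\ge\tilde L(\beta(w)).
\end{equation}

\noindent {\it Step 2. $\beta$ is increasing.} \ Given $w_1<w_2<w_3$ in $B$, choose $L$ with $L(w_2)=0$. The set $A$ accumulates at $0$ from both sides, so (\ref{e6}) gives
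$$
\tilde L\beta(w_1)<\tilde L\beta(w_2)=0<\tilde L\beta(w_3).
$$
Thus $\beta$ is monotone. It is increasing because $\beta(0)=0$ and $\beta(1)=1$.

\medskip
\noindent {\it Step 3. Comparison of ratios.} \ For an increasing triple put $R(t_1,t_2,t_3)=(t_2-t_1)/(t_3-t_1)$. For increasing triples ${\bf v}$ in $A$ and ${\bf w}$ in $B$, we claim that
\begin{equation}\label{e7}
R({\bf v})<R({\bf w})\ \Rightarrow\ R(\alpha{\bf v})\le R(\beta{\bf w}),\qquad
R({\bf v})>R({\bf w})\ \Rightarrow\ R(\alpha{\bf v})\ge R(\beta{\bf w}).
\end{equation}
In the first case, take the affine map sending $w_1,w_3$ to $v_1,v_3$ and subtract a small constant. The resulting map satisfies $L(w_1)<v_1$, $L(w_2)>v_2$ and $L(w_3)<v_3$. Put $t_i=\tilde L\beta(w_i)$. By (\ref{e6}),
$$
t_1\le\alpha(v_1),\qquad t_2\ge\alpha(v_2),\qquad t_3\le\alpha(v_3).
$$
In particular $t_1<t_2$, so $\tilde L$ is increasing, and $R(\beta{\bf w})=R(t_1,t_2,t_3)\ge R(\alpha{\bf v})$. In the second case, add a small constant instead.

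\medskip
\noindent {\it Step 4. A power law.} \ Fix $v<v'$ in $A$, $w<w'$ in $B$, and a positive $v_*\in A$. For any $s>0$ we can let $i,j\to\infty$ with $\mu^i\lambda^j\to s$. Take ${\bf v}=(v,v',\mu^iv_*)$ and ${\bf w}=(w,w',\lambda^{-j})$. Then
$$
\frac{R({\bf v})}{R({\bf w})}\to\frac{s_0}{s},\qquad
\frac{R(\alpha{\bf v})}{R(\beta{\bf w})}=\frac{\tilde s_0\,(1+o(1))}{\tilde\mu^i\tilde\lambda^j},
$$
where
$$
s_0=\frac{v'-v}{v_*(w'-w)},\qquad
\tilde s_0=\frac{\alpha(v')-\alpha(v)}{\alpha(v_*)\,(\beta(w')-\beta(w))}.
$$
Write $\tilde\mu=\mu^\theta$ and $\tilde\lambda=\lambda^{\theta'}$, so that $\tilde\mu^i\tilde\lambda^j=(\mu^i\lambda^j)^\theta\lambda^{(\theta'-\theta)j}$. By (\ref{e7}), this quantity is bounded below when $s>s_0$ and bounded above when $s<s_0$. Hence $\theta'=\theta$.

Letting $s$ tend to $s_0$ from each side, we find $\tilde s_0=s_0^\theta$. Since the pairs $v<v'$ and $w<w'$ were arbitrary, there are constants $C,C'>0$ with
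$$
\alpha(v')-\alpha(v)=C(v'-v)^\theta,\qquad\beta(w')-\beta(w)=C'(w'-w)^\theta .
$$
Applied to three points of $A$, the first identity gives $(l+l')^\theta=l^\theta+l'^\theta$ for some $l,l'>0$. Therefore $\theta=1$. Since $\alpha(0)=\beta(0)=0$, both maps are linear. \hfill$\square$

\end{document}
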